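\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}\newcommand{\E}{\mathbb{E}}\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}\newcommand{\tun}{\mathbf{1}}\newcommand{\TV}{\mathrm{TV}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title[Infinite-dimensional densities for $\Phi^4_3$]{Infinite-dimensional densities for the dynamic $\Phi^4_3$ model with degenerate, non-Markovian noise}
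\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $\Phi^4_3$ equation on the torus, driven by a stationary Gaussian noise which may be as rough as white noise, correlated in time, and absent from most Fourier modes. Under a H\"ormander-type condition on finitely many modes, we prove that there is a unique stationary solution, and that after any positive time the law of every solution is equivalent to the stationary law on path space. For noises that are white in time, the condition is necessary and sufficient for the strong Feller property. The proof bounds the Malliavin derivative from below by shifting the noise in complex directions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the dynamic $\Phi^4_3$ model
\begin{equation}\label{Eq:Phi4}
\partial_t u=\Delta u-u^3+Cu+\xi,\qquad u(0)=u_0,
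\end{equation}
on $\T^3=(\R/\Z)^3$. Here $\xi$ is a stationary Gaussian noise and $C$ is a renormalisation constant, which is infinite when $\xi$ is rough. For space-time white noise, local solutions were constructed by Hairer \cite{H14} and by Catellier and Chouk \cite{CC}, and global ones by Mourrat and Weber \cite{MW}.

Gassiat and Labb\'e \cite{GL} proved that finitely many space-time averages of $u$ have a joint density, for a class of noises which may be degenerate and need not be white in time. They point out that for white noise there is a statement about the whole solution: by the strong Feller property \cite{HM18}, the law of $u(t)$ is absolutely continuous with respect to the invariant measure. We prove a statement of this kind for degenerate and non-Markovian noises.

We allow any noise with a bounded spectral density $\sigma(\omega,k)$, $(\omega,k)\in\R\times\Z^3$ (Assumption \ref{asn:Bounded}). Call a mode $k$ \emph{active} if $\int(1+|\omega|)^{-q}\sigma(\omega,k)^{-1}d\omega<\infty$ for some $q$. Our only non-degeneracy condition (Assumption \ref{asn:Gen}) is that the sums of two active modes generate the group $\Z^3$. For instance, one may take
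\[
\sigma(\omega,k)=\tun_K(k)\Big(1+\frac{\omega^2}{1+|k|^4}\Big)^{-l},\qquad l\ge0,
\]
where $K$ consists of $1000\,\Z^3$ and the six neighbours of the origin. This noise requires an infinite renormalisation, misses most modes, and for $l>0$ is correlated in time.

Solutions are global and take values in the H\"older--Besov space $\cC^{-3/5}$, see Proposition \ref{Prop:Sol}. We write $\Phi_{s,t}$ for the solution flow. Our main result is the following.

\begin{theorem}\label{Th:Main}
Let $\xi$ satisfy Assumptions \ref{asn:Bounded} and \ref{asn:Gen}.
\begin{enumerate}
\item Almost surely, there is exactly one solution $u^*$ defined for all $t\in\R$. It is stationary, and $\Phi_{s,t}(v)\to u^*(t)$ in $\cC^{-3/5}$ as $s\to-\infty$, uniformly in $v$.
\item For all $T>0$ and $u_0\in\cC^{-3/5}$, the law of $(u(t))_{t\ge T}$ on $C([T,\infty),\cC^{-3/5})$ has an almost surely positive density with respect to the law of $(u^*(t))_{t\ge T}$. As an element of $L^1$, this density depends continuously on $u_0$.
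\end{enumerate}
\end{theorem}

In particular the laws of $u(t)$, for all $t>0$ and all $u_0$, have the same null sets. In the Markovian case our condition is sharp.

\begin{theorem}\label{Th:Markov}
Let $\sigma(\omega,k)=q_k^2$ with $(q_k)$ bounded, and let $K=\{k:q_k\ne0\}$. The transition kernels $P_t$ of \eqref{Eq:Phi4} are strong Feller for all $t>0$ if and only if $K+K$ generates $\Z^3$. In that case there is a unique invariant measure $\mu$, all the $P_t(u_0,\cdot)$ are equivalent to it, and $\sup_{u_0}\|P_t(u_0,\cdot)-\mu\|_\TV\le Ce^{-ct}$ for some $C,c>0$.
\end{theorem}

Some restriction on the decay of $\sigma$ is also needed. Proposition \ref{Prop:Counter} exhibits a noise which forces every mode and is covered by \cite{GL}, but for which Theorem \ref{Th:Main}(2) fails.

Let us compare these results with earlier work. For singular equations driven by white noise, the strong Feller property is due to Hairer and Mattingly \cite{HM18} and the support theorem to Hairer and Sch\"onbauer \cite{HS}. Together they give the equivalence of the transition probabilities. Synchronisation in that case was proved by Gess and Tsatsoulis \cite{GT}. The argument of \cite{HM18} shifts the noise in arbitrary $L^2$ directions, which is impossible here. For more general noises, the results on singular equations that we know of concern finite-dimensional projections \cite{GL,Sch}.

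For non-singular equations with degenerate noise, the hypoelliptic theory gives densities for projections and the \emph{asymptotic} strong Feller property \cite{MP,HM06,HM11,GH}. The strong Feller property itself was obtained by Eckmann and Hairer \cite{EH} when all but finitely many modes are forced. The lack of a H\"ormander criterion for it is discussed in \cite[Section 3]{HM06}. For its links with control theory we refer to \cite{MvN,LX}; the first of these treats fractional noises.

\subsection*{Outline of the proof.}
We construct a shift of the noise, acting on finitely many modes, which almost preserves its law and makes two nearby solutions coincide at time $T$. As in the method of Lebeau and Robbiano \cite{LR}, we use infinitely many time intervals accumulating at $T$. On each of them the distance is halved by a change of variables in the spirit of Kuksin, Nersesyan and Shirikyan \cite{KNS}. In time $N^{-15/8}$, dissipation takes care of the frequencies above $N$. The scheme converges if the frequencies below $N$ can be corrected at a cost $\exp(N^\gamma)$ with $\gamma<15/8$.

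This lower bound on the Malliavin derivative is the main difficulty. We have no martingale structure and no spatial smoothness to work with, and the approximations available for \eqref{Eq:Phi4} make errors much larger than the quantity to be bounded.

We use instead that the solution is a holomorphic function of the shift. A quantitative version of the saturation method of Agrachev and Sarychev \cite{AS} (see \cite{GHM} for cubic equations) yields complex controls $g_1,\dots,g_M$ such that the shift $\sum z_ig_i$ moves the solution approximately by a multiple of $(\sum z_i^m)e^{2\pi in\cdot x}$, with $m\lesssim N$. We then show that the gradient of \emph{any} holomorphic function close to $\sum z_i^m$ is very small only on a set of relative measure $2^{-M}$. For $M$ a large power of $N$, this beats the entropy of the set of relevant solutions of the dual equation.

\subsection*{Other SPDEs and other noises.}
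The cubic structure enters the construction of the shift only in Section \ref{Sec:Shifts}. The rest of that construction uses holomorphy and parabolic smoothing, and we expect it to apply to other equations. We do not determine the optimal decay of $\sigma$ in $\omega$. We also leave open whether the roughness assumption of \cite{GL} alone implies Theorem \ref{Th:Main}.

\subsection*{Organisation of the paper.}
Section \ref{Sec:Noise} discusses the assumptions. Section \ref{Sec:Setting} collects the analytic tools, two of which are proved in Section \ref{Sec:Tech}. The controls are built in Section \ref{Sec:Shifts}, the Malliavin derivative is bounded from below in Section \ref{Sec:Malliavin}, and the theorems are proved in Section \ref{Sec:Densities}.

\subsection*{Notations.}
We set $e_n(x)=e^{2\pi in\cdot x}$. The space $\cC^\gamma$, with norm $\|\cdot\|_\gamma$, is the closure of the smooth functions in $B^\gamma_{\infty,\infty}(\T^3)$. Solutions of \eqref{Eq:Phi4} are real, but their perturbations may be complex. We use freely the interpolation inequalities, the heat semigroup estimates, and the bound $\|fg\|_{a\wedge b}\lesssim\|f\|_a\|g\|_b$ for $a+b>0$, see \cite{BCD}. Throughout,
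\[
\alpha=0.51,\qquad\beta=0.6,\qquad X=\cC^\beta .
\]
We denote by $\Pi_L$ a smooth Fourier cutoff to the modes $|n|\le L$, by $\D$ the open unit disc, and by $\xi_{<t}$ the restriction of $\xi$ to $(-\infty,t)\times\T^3$. Finally $\|\mu-\mu'\|_\TV=\sup_A|\mu(A)-\mu'(A)|$.

\section{Assumptions on the noise}\label{Sec:Noise}

Let $\P$ be the law of a real, centred Gaussian tempered distribution $\xi$ on $\R\times\T^3$ with
\[
\E|\langle\xi,\varphi\rangle|^2=\frac1{2\pi}\sum_{k\in\Z^3}\int_\R|\hat\varphi(\omega,k)|^2\sigma(\omega,k)\,d\omega,\qquad\sigma(-\omega,-k)=\sigma(\omega,k).
\]
Its Cameron--Martin space $\cH$ is normed by the same expression with $1/\sigma$ in place of $\sigma$.

\begin{assumption}\label{asn:Bounded}
The function $\sigma$ is bounded.
\end{assumption}

This gives $\|h\|_{L^2}\lesssim\|h\|_\cH$. All the noises of \cite{GL} satisfy it, by \cite[Proposition 2.1]{GL}.

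\begin{assumption}\label{asn:Gen}
There are a finite symmetric set $K_0\subset\Z^3$ and an integer $q\ge1$ such that $K_0+K_0$ generates $\Z^3$ and $\int(1+|\omega|)^{-q}\sigma(\omega,k)^{-1}d\omega<\infty$ for all $k\in K_0$.
\end{assumption}

Let $E$ be the complex span of the $e_k$, $k\in K_0$. We write $|w|$ for the norm of $w\in L^2(\R,E)$. A \emph{control} is an element $g$ of $C_c^\infty(\R,E)$, and its \emph{size} is $\|g\|_{C^q}$. For controls supported in a fixed bounded interval, Assumption \ref{asn:Gen} yields
\begin{equation}\label{Eq:Size}
|g|+\|\operatorname{Re}g\|_\cH+\|\operatorname{Im}g\|_\cH\lesssim\|g\|_{C^q}.
\end{equation}

The next result shows that one cannot simply ask for $\sigma>0$ almost everywhere. It is not used later.

\begin{proposition}\label{Prop:Counter}
There is an even $R\in C_c^\infty(\R^4)$ such that, if $\xi$ is the convolution of white noise with $R$, then $\cH$ is dense in $L^2$, but the law of $u(1)$ is not continuous in total variation at $u_0=0$.
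\end{proposition}

\begin{proof}
Take $R(t,x)=a(t)b(x)$, where $a\ne0$ is of Gevrey order $5/4$ and the periodisation of $b$ is $\sum_k\exp(-e^{|k|})e_k$. Then $\sigma>0$ almost everywhere, so $\cH$ is dense. The noise is smooth, and \eqref{Eq:Phi4} is a classical equation with $C$ finite.

Multiply $\xi$ by a time cutoff of the same Gevrey order, equal to $1$ on $[0,1]$, and expand it in a space-time Fourier series. With probability at least $3/4$, the coefficient of index $(j,k)$ is bounded by $C_0\exp(-c|j|^{4/5}-e^{|k|}/2)$ for all $(j,k)$. These bounds define a compact set $\cK\subset C([0,1]\times\T^3)$. For large $L$, it is covered by $\exp(L^{2.3})$ sets of diameter $e^{-L}$.

Let $V_N$ be the set of cosine polynomials of degree at most $N$ with coefficients in $e^{-N^2}\Z\cap[0,N^{-5}]$. It has at least $\exp(cN^5)$ elements. For $\xi\in\cK$ and $v\in V_N$, the solutions are uniformly bounded and uniformly Lipschitz in $\xi$. The difference $r$ of two such solutions with the same noise solves $\partial_tr=\Delta r+Vr$ with $V$ bounded. The quotient $\Gamma=\|\nabla r\|_{L^2}^2/\|r\|_{L^2}^2$ satisfies
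\[
\Gamma'=\frac{-2\|(\Delta+\Gamma)r\|_{L^2}^2-2\langle(\Delta+\Gamma)r,Vr\rangle}{\|r\|_{L^2}^2}\le\tfrac12\|V\|_{L^\infty}^2 .
\]
Hence $\Gamma\lesssim N^2$, and $\|r(1)\|_{L^2}\ge e^{-C_1N^2}$ for distinct initial data.

Take $L=2C_1N^2$. It follows that no point belongs to more than $\exp(C_2N^{4.6})$ of the compact sets $A_v=\{\Phi_{0,1}(v):\xi\in\cK\}$, $v\in V_N$. If continuity held, then for large $N$ the law of $\Phi_{0,1}(0)$ would give mass at least $1/2$ to every $A_v$. Summing over $v$ gives a contradiction.
\end{proof}

\section{The analytic setting}\label{Sec:Setting}

\subsection{Solutions and their linearisation}

Let $\xi_\eps$ be the convolution of $\xi$ with a smooth, compactly supported mollifier at parabolic scale $\eps$. We take the mollifier to be supported in positive times, and let $\eps\to0$ along the negative powers of $2$. Consider
\begin{equation}\label{Eq:Reg}
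\partial_tu_\eps=\Delta u_\eps-u_\eps^3+C_\eps u_\eps+\xi_\eps .
\end{equation}
The following two propositions only need Assumption \ref{asn:Bounded}. They are derived in Section \ref{Sec:Tech} from the deterministic theory of \cite{MW} and from the transformation of Jagannath and Perkowski \cite{JP}.

\begin{proposition}\label{Prop:Sol}
There are constants $C_\eps$, an exponent $\vartheta\in(0,0.04)$ and a Borel set $\Omega_0$ of full measure, invariant under time translations, such that the following holds for $\xi\in\Omega_0$ and $s\in\R$.
\begin{enumerate}
\item The solution of \eqref{Eq:Reg} started at time $s$ from $v\in\cC^{-\beta}$ converges in $C([s,\infty),\cC^{-\beta})$ to a limit $\Phi_{s,\cdot}(v)$. The $\Phi_{s,t}$ form a flow of continuous maps.
\item The convergence holds locally uniformly on $(s,\infty)$ in $\cC^{-\alpha}$, and the limit is locally $\vartheta$-H\"older on $(s,\infty)$ with values in $\cC^{-\alpha}$.
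\item One has $\sup_v\|\Phi_{s,s+1}(v)\|_{-\alpha}<\infty$.
\end{enumerate}
\end{proposition}

Any fixed constant may be added to $C_\eps$. From now on $u(t)=\Phi_{0,t}(u_0)$, and we allow $u_0$ to be a Borel function of $\xi_{<0}$.

\begin{proposition}\label{Prop:J}
For $\xi\in\Omega_0$, the propagators of $\partial_t-\Delta+3u_\eps^2-C_\eps$ converge to an evolution family $J_{s,t}=J^\xi_{s,t}$, $0<s\le t$. For $-1<a\le b<1$ and $s<t$ in a compact subset of $(0,\infty)$,
\begin{align}
\|J_{s,t}f\|_b&\lesssim(t-s)^{-\frac{b-a}2}\|f\|_a,\label{Eq:J1}\\
\|J_{s,t}f-f\|_a&\lesssim(t-s)^{\frac{b-a}2}\|f\|_b.\label{Eq:J2}
\end{align}
The convergence holds in the weighted operator norms corresponding to \eqref{Eq:J1}.
\end{proposition}

The set $\Omega_0$ is defined by the convergence of finitely many processes, whose values at time $t$ depend only on $\xi_{<t}$. A quantity built from the equation up to time $t$ makes sense as soon as this convergence holds on $(-\infty,t]$, and we set it to zero otherwise. It is then a Borel function of $\xi_{<t}$.

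\subsection{The shifted equation}

Set $\cN(r)=3ur^2+r^3$. For complex data $y$ and $w\in L^2(\R,E)$, let $S_{s,t}(y,w)=S^\xi_{s,t}(y,w)$ be the value at time $t$, when it exists, of the solution of
\begin{equation}\label{Eq:Shifted}
r(t)=r^0(t)-\int_s^tJ_{t',t}\,\cN(r)(t')\,dt',\qquad r^0(t)=J_{s,t}y+\int_s^tJ_{t',t}w(t')\,dt'.
\end{equation}
Since $E$ is finite-dimensional, the last integral is $O((t-s)^{1/2}|w|)$ in $\cC^{0.9}$.

\begin{lemma}\label{Lem:Local}
Let $Q\ge1$ and $0<t-s\le cQ^{-20}$, with $c$ small enough.
\begin{enumerate}
\item If $\|y\|_{-\beta}+|w|\le Q$, the solution exists on $[s,t]$ and
\[
\|r(t)-r^0(t)\|_{-\beta}+(t-s)^\beta\|r(t)-r^0(t)\|_\beta\lesssim Q^3(t-s)^{0.1}.
\]
\item If $\sup_{[s,t]}\|r^0\|_\beta\le Q$, the solution exists on $[s,t]$ and $\|r(t)-r^0(t)\|_{0.9}\lesssim Q^3(t-s)^{1/4}$.
\end{enumerate}
For all $s<t$, the domain of $S_{s,t}$ is open and $S_{s,t}$ is holomorphic on it, with values in $X$.
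\end{lemma}

\begin{proof}
We have
\begin{equation}\label{Eq:N}
\|\cN(r)\|_{-\alpha}\lesssim\|r\|_{L^\infty}\|r\|_{0.52}+\|r\|_{L^\infty}^3,
\end{equation}
and a similar bound for differences. If $\|r(t)\|_{-\beta}+(t-s)^\beta\|r(t)\|_\beta\lesssim Q$, the right-hand side is $O(Q^3(t-s)^{-0.9})$ by interpolation. If $\|r\|_\beta\lesssim Q$, it is $O(Q^3)$. Both statements then follow from \eqref{Eq:J1} and the contraction principle. The Picard iterates are polynomials in $(y,w)$ and converge locally uniformly. This gives holomorphy for short times, and the general case follows by composition.
\end{proof}

By Cauchy's estimates, if $(y,w)$ ranges over a fixed ball of $X\times L^2$ and $t-s$ is small, the first two derivatives of $S_{s,t}$ are bounded. Moreover $\|S_{s,t}\|_{0.9}\lesssim(t-s)^{-0.15}$ there, so that
\begin{equation}\label{Eq:Smoothing}
\|(1-\Pi_L)D_yS_{s,t}(y,w)\|_{X\to X}\lesssim\big(L^2(t-s)\big)^{-0.15}.
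\end{equation}
Note also that $S_{s,t}(0,0)=0$ and $D_yS_{s,t}(0,0)=J_{s,t}$.

\begin{lemma}\label{Lem:Consistency}
Let $h\in L^2(\R,E)$ be real and supported in positive times, and suppose that $\xi$ and $\xi+h$ belong to $\Omega_0$. Let $u'$ be a solution driven by $\xi+h$, started at time $0$, and let $r=u'-u$. Then $r(t)=S^\xi_{s,t}(r(s),h)$ for $0<s\le t$. If $u'(0)=u_0$, then $J^{\xi+h}_{s,t}=D_yS^\xi_{s,t}(r(s),h)$.
\end{lemma}

\begin{proof}
Both identities hold for \eqref{Eq:Reg}. On short time intervals they pass to the limit, because the fixed point in Lemma \ref{Lem:Local}(1) depends continuously on $(J,u,y,w)$. These intervals can be concatenated since $\|r\|_{-\beta}$ is locally bounded.
\end{proof}

We now fix $T>0$ and a Borel set $\Omega_1\subset\Omega_0$ on which the H\"older norm of $u$ and each of the constants in \eqref{Eq:J1}--\eqref{Eq:J2}, relative to $[T/2,T]$, are bounded. Its probability can be taken arbitrarily close to $1$. In Sections \ref{Sec:Shifts} and \ref{Sec:Malliavin}, all times lie in $[T/2,T]$ and all estimates are uniform over $\Omega_1$.

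\section{Complex shifts}\label{Sec:Shifts}

\subsection{Approximate translations}

A \emph{level} is a large even integer $Q$.

\begin{definition}\label{Def:Produce}
Let $\theta=Q^{-30}$. A control $g$ supported in $(0,\theta)$ \emph{produces $f$ at level $Q$} if, for all $\xi\in\Omega_1$, all $s$, and all $\|y\|_\beta\le Q$ and $|w|\le Q$, the following solution exists and satisfies
\[
\big\|S_{s,s+\theta}\big(y,w+g(\cdot-s)\big)-J_{s,s+\theta}y-f\big\|_\beta\le Q^{-1}.
\]
\end{definition}

For $t-s\le\theta$ and $\|y\|_\beta,\|f\|_1,|w|\lesssim Q$, Lemma \ref{Lem:Local}(2) and \eqref{Eq:J2} give
\begin{equation}\label{Eq:Free}
\|S_{s,t}(y+f,w)-J_{s,t}y-f\|_\beta\lesssim Q^{-3}.
\end{equation}

\begin{lemma}\label{Lem:Sum}
The following holds for $Q$ large enough.
\begin{enumerate}
\item Fix $\zeta\in C_c^\infty((0,1))$ with integral $1$. If $f\in E$ and $\|f\|_1\le Q$, then $\theta^{-1}\zeta(\cdot/\theta)f$ produces $f$ at level $Q$.
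\item Let $M\le Q^{1/2}$ and $\sum_{i\le M}\|f_i\|_1\le Q$. If $g_i$ produces $f_i$ at level $Q^2$, then the concatenation $\sum_ig_i(\cdot-(i-1)Q^{-60})$ produces $\sum_if_i$ at level $Q$, with an error $O(Q^{-3/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $r^0$ is $O(Q)$ in $X$, and $r^0(s+\theta)=J_{s,s+\theta}y+f+O(Q^{-3})$ by \eqref{Eq:J2}. We conclude by Lemma \ref{Lem:Local}(2). In (2), let $t_i=s+iQ^{-60}$. By induction, the state at time $t_i$ is
\[
J_{s,t_i}y+\sum_{l\le i}J_{t_l,t_i}\big(f_l+O(Q^{-2})\big),
\]
which has norm $O(Q)\le Q^2$. We conclude by \eqref{Eq:J2} and \eqref{Eq:Free}.
\end{proof}

The next lemma is where the singular nature of the equation has to be dealt with. A large, rapidly oscillating perturbation multiplies the whole solution by a function, including its rough part $u$. We undo this multiplication after inserting a translation. Set
\[
p_0=\lceil30/\vartheta\rceil,\qquad\delta=Q^{-p_0},\qquad\nu=\delta^{p_0}.
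\]

\begin{lemma}\label{Lem:Conj}
There is $c_0>0$ such that the following holds for large $Q$.
\begin{enumerate}
\item Let $\|\varphi_1\|_1,\|\varphi_2\|_1\le c_0$ and $\|f\|_1\le Q$. Let $\varphi(t)$ equal $\varphi_1,\varphi_2,i\varphi_1,i\varphi_2$ on the four successive intervals $[l\delta,(l+1)\delta)$ of $[0,4\delta)$, and $0$ elsewhere. Set $\varsigma(t)=(-1)^{\lfloor t/\nu\rfloor}$ and $\psi=\delta^{-1/2}\varsigma\varphi$. Suppose that each jump of $\psi+f\tun_{t\ge2\delta}$ is produced at level $\nu^{-2}$ by some control. Then the sum of these controls, translated by times depending only on $Q$, produces $e^\chi f$ at level $Q$, where $\chi=3(\varphi_1^2+\varphi_2^2)$.
\item Let $\varphi\in\cC^1$, and let $Q$ be large depending on $\varphi$. If two controls produce $\delta^{-1/3}\varphi$ and $-\delta^{-1/3}\varphi$ at level $\nu^{-2}$, then a sum of translates of them produces $-\varphi^3$ at level $Q$.
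\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) in four steps. Relabel time so that $s=-\delta$, and let $t_i=i\nu$. Note that $\delta/\nu$ is an even integer.

\textit{Step 1: an equation with jumps.} Place the control associated with the jump at $t_i$ in the window $(t_i-\nu^{60},t_i)$. Let $r$ agree with the controlled solution outside the windows, and let it follow the equation with forcing $w$ alone inside them. As long as $\|r\|_\beta\le\nu^{-2}$, Definition \ref{Def:Produce} and \eqref{Eq:Free} show that $r(t_i)-r(t_i-)$ is the prescribed jump plus an error $o_i$, with $\|o_i\|_\beta\le2\nu^2$.

Let $y_1=r(0-)$. By Lemma \ref{Lem:Local}(2), $y_1=J_{-\delta,0}y+O(Q^3\delta^{1/4})$ in $X$. On $[0,4\delta]$, the function $v=r-\psi$ solves
\begin{equation}\label{Eq:v}
\begin{split}
v(t)={}&J_{0,t}y_1+\tun_{t\ge2\delta}J_{2\delta,t}f+\int_0^tJ_{t',t}w\,dt'+\sum_{t_i\le t}J_{t_i,t}o_i+\cE(t)\\
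&-\int_0^tJ_{t',t}\big[3\delta^{-1}\varphi^2(u+v)+\cN(v)+\varsigma F\big]dt',
\end{split}
\end{equation}
where, after a summation by parts,
\[
\cE(t)=\sum_{t_i\le t}J_{t_{i+1}\wedge t,t}\big(J_{t_i,t_{i+1}\wedge t}-1\big)\psi(t_i),\qquad F=\delta^{-3/2}\varphi^3+3\delta^{-1/2}\varphi\,(2uv+v^2).
\]

\textit{Step 2: a priori bound.} We use the norm $\tn v=\|v\|_{-\alpha}+\delta^{(\alpha+\beta)/2}\|v\|_\beta$. By \eqref{Eq:J1}, an integrand bounded by $A$ in $\cC^{-\alpha}$ contributes $O(\delta A)$ to it. Suppose that $\tn v\le C_1Q$ on $[0,t)$. By interpolation, on this interval,
\begin{equation}\label{Eq:vbounds}
\|v\|_{L^\infty}\lesssim C_1Q\delta^{-0.255},\qquad\|v\|_{0.52}\lesssim C_1Q\delta^{-0.515},\qquad\|v\|_\beta+\|r\|_\beta\le\delta^{-0.6}.
\end{equation}
In particular $r$ extends to time $t$. We bound the terms of \eqref{Eq:v} in turn.

The first two terms are $O(Q)$ and the next two are $O(Q\delta^{1/2})$. The term containing $\varphi^2$ is $O(c_0^2(1+C_1Q))$. By \eqref{Eq:N}, the term $\cN(v)$ gives $O((C_1Q)^3\delta^{0.23})$.

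For $\cE$, apply \eqref{Eq:J2} and \eqref{Eq:J1} with the exponents $\pm(1-\kappa)$, where $\kappa=0.01/p_0$. For $\gamma\in\{-\alpha,\beta\}$, treating the last two terms of the sum separately, we find
\[
\|\cE(t)\|_\gamma\lesssim\delta^{-1/2}\Big(\nu^{\frac{1-\kappa-\gamma}2}+\sum_{t-t_{i+1}\ge\nu}\nu^{1-\kappa}(t-t_{i+1})^{-\frac{1-\kappa+\gamma}2}\Big)\lesssim\delta^{-\gamma/2}\nu^{-\kappa}.
\]
Since $\nu^{-\kappa}=\delta^{-0.01}$, this gives $\tn{\cE(t)}\lesssim\delta^{0.24}$.

It remains to treat $\varsigma F$. We have $\|F\|_{-\alpha}\le\delta^{-2}$. Let $t'\in[t_{2i},t_{2i+1})$ with $t'+\nu<t$. Then $\varphi(t'+\nu)=\varphi(t')$, and the only jump of $v$ in $(t',t'+\nu]$ is $o_{2i+1}$. Restarting the equation for $r$ at time $t'$ and using \eqref{Eq:J2} and \eqref{Eq:vbounds}, we get
\[
\|v(t'+\nu)-v(t')\|_{0.52}\lesssim\delta^{-2}\nu^{0.04},\qquad\text{hence}\qquad\|F(t'+\nu)-F(t')\|_{-\alpha}\lesssim\delta^{-4}\nu^\vartheta .
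\]
The times $t'$ and $t'+\nu$ carry opposite signs, so together they contribute
\[
J_{t'+\nu,t}\big[(J_{t',t'+\nu}-1)F(t')+F(t')-F(t'+\nu)\big].
\]
The bracket is $O(\delta^{-4}\nu^\vartheta)$ in $\cC^{-\beta}$, and the norm of $J_{t'+\nu,t}:\cC^{-\beta}\to\cC^\beta$ is integrable in $t'$. What is left unpaired is an interval of length at most $2\nu$, which contributes $O(\delta^{-2}\nu^{0.4})$ in $X$. By the choice of $p_0$, the whole term is $O(\delta)$ in $X$.

Taking $c_0$ small, then $C_1$ large, then $Q$ large, we obtain $\tn{v(t)}\le C_1Q/2$. By local existence and right continuity, all these bounds hold on $[0,4\delta]$.

\textit{Step 3: the averaged equation.} We now work in $\cC^{-\beta}$. By \eqref{Eq:J2} and the H\"older continuity of $u$, we may replace $J$ by the identity and $u(t')$ by $u(0)$ in the three terms of \eqref{Eq:v} that are not small. Thus $U=u(0)+v$ satisfies
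\[
U(t)=u(0)+y_1+\tun_{t\ge2\delta}f-3\delta^{-1}\int_0^t\varphi^2U\,dt'+O(Q^3\delta^\vartheta).
\]
Multiplication by $\varphi^2$ is bounded on $\cC^{-\beta}$. The propagator of this linear equation is $e^{-\chi}$ over $[0,2\delta]$ and $e^\chi$ over $[2\delta,4\delta]$. By Gronwall's lemma, $U(4\delta)=u(0)+y_1+e^\chi f+O(Q^3\delta^\vartheta)$. Since $\psi(4\delta)=0$, this means that
\[
\|r(4\delta)-J_{-\delta,4\delta}y-e^\chi f\|_{-\beta}\lesssim Q^3\delta^\vartheta\le Q^{-27}.
\]

\textit{Step 4: smoothing.} No control acts during the remaining time, which exceeds $\theta/2$. By Lemma \ref{Lem:Local}(1) and Cauchy's estimate, the flow over that time is Lipschitz from a ball of radius $O(Q)$ in $\cC^{-\beta}$ to $X$, with constant $O(\theta^{-\beta})=O(Q^{18})$. Together with \eqref{Eq:Free}, this proves (1).

For (2), take $\psi=\delta^{-1/3}\varphi\tun_{[0,\delta)}$ and $f=0$, and argue on $[0,\delta]$. The bracket in \eqref{Eq:v} becomes
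\[
\delta^{-1}\varphi^3+3\psi^2(u+v)+3\psi(2uv+v^2)+\cN(v).
\]
By \eqref{Eq:vbounds}, the last three terms contribute $O(Q^3\delta^{0.15})$ to $\tn v$, and no cancellation is needed. The bound on $\cE$ is unchanged. Hence $r(\delta)=y_1-\varphi^3+O(Q^3\delta^\vartheta)$ in $\cC^{-\beta}$, and Step 4 applies.
\end{proof}

\subsection{Producing monomials}

For a large integer $N$, let $Q_N=2\lceil\exp(N^{0.55})\rceil$.

\begin{proposition}\label{Prop:Monomial}
There is a constant $C$ such that the following holds for large $N$. For every $|n|\le N$ and $|a|\le1$, there are an integer $1\le m\le CN$ and a control $g$ of size at most $Q_N^C$ such that, for all $z\in\D$, the control $zg$ produces $az^me_n$ at level $Q_N^2$.
\end{proposition}

\begin{proof}
We consider families, indexed by $N$, of sets of pairs $(m,n)$ with $m+|n|\lesssim N$. Call such a family \emph{admissible} if for every integer $k\ge2$ there is $k'$ with the following property: for $N$ large, every pair $(m,n)$ in the $N$-th set and every $|a|\le Q_N^{k-1}$, there is a control $g$ of size at most $Q_N^{k'}$ such that $zg$ produces $az^me_n$ at level $Q_N^k$ for all $z\in\D$. The pairs $(1,n)$ with $n\in K_0$ are admissible by Lemma \ref{Lem:Sum}(1).

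We claim that if $(m_l,n_l)$, $l=0,1,2$, range over an admissible family and $0\le j\lesssim\sqrt N$, then the pairs
\begin{equation}\label{Eq:Rule}
\big(m_0+j(m_1+m_2),\;n_0+j(n_1+n_2)\big)
\end{equation}
are admissible. Write $\mathsf e_l=z^{m_l}e_{n_l}$ and $Q=Q_N^k$, and let $|a|\le Q_N^{k-1}$. For each $N$-th root of unity $\zeta$, choose $c$ with $12c^2=N^{-4}\zeta$ and set
\[
\varphi_1=c(\mathsf e_1+\mathsf e_2),\qquad\varphi_2=ic(\mathsf e_1-\mathsf e_2),\qquad f_\zeta=a\,j!\,N^{4j-1}\zeta^{-j}\mathsf e_0 .
\]
Then $\|\varphi_1\|_1+\|\varphi_2\|_1\lesssim N^{-1}$ and $\chi=\chi_\zeta=N^{-4}\zeta\,\mathsf e_1\mathsf e_2$. Since $j!\,N^{4j}\le\exp(C\sqrt N\log N)$, we also have $\sum_\zeta\|e^{\chi_\zeta}f_\zeta\|_1\le Q$.

Apply Lemma \ref{Lem:Conj}(1) at level $Q^2$, so that $\nu^{-1}$ is a fixed power of $Q_N$. The jumps are linear combinations of $\mathsf e_0,\mathsf e_1,\mathsf e_2$, with coefficients independent of $z$ and bounded by $\nu^{-1}$. By admissibility at level $\nu^{-4}$ and Lemma \ref{Lem:Sum}(2), each jump is produced at level $\nu^{-2}$ by $z$ times a control independent of $z$. So $e^{\chi_\zeta}f_\zeta$ is produced at level $Q^2$ by a control of the same form. A second use of Lemma \ref{Lem:Sum}(2) produces, at level $Q$,
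\[
\sum_\zeta e^{\chi_\zeta}f_\zeta=a\,\mathsf e_0(\mathsf e_1\mathsf e_2)^j+a\sum_{l\ge1}\frac{j!\,N^{-4lN}}{(j+lN)!}\,\mathsf e_0(\mathsf e_1\mathsf e_2)^{j+lN}.
\]
The last term is $O(e^{-N})$ in $X$ and is absorbed in the error. The size of the control is at most a fixed power of $Q_N$. This proves the claim.

List the pairs of elements of $K_0$ as $(k_i,k_i')$, $i\le I$, and fix $k_0\in K_0$. By Assumption \ref{asn:Gen} and the symmetry of $K_0$, every $|n|\le N$ can be written as
\[
n=k_0+\sum_{i\le I}l_i(k_i+k_i'),\qquad0\le l_i\lesssim N.
\]
Let $L=\lceil\sqrt N\rceil$ and $l_i=a_iL+b_i$, with $0\le a_i,b_i\lesssim\sqrt N$. By \eqref{Eq:Rule}, the pair $(2L-1,k_i+(L-1)(k_i+k_i'))$ is admissible. Using it together with $(1,k_i')$, one application of \eqref{Eq:Rule} adds $a_iL(k_i+k_i')$ to the mode. Another one adds $b_i(k_i+k_i')$. Starting from $(1,k_0)$, we reach $(1+2\sum l_i,n)$ after $3I$ applications in all, and this number does not depend on $N$.
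\end{proof}

We will also need a qualitative statement for real controls.

\begin{proposition}\label{Prop:Real}
Every real trigonometric polynomial is produced by a real control at every sufficiently high level.
\end{proposition}

\begin{proof}
Let $V$ be the set of real trigonometric polynomials all of whose real multiples have this property. By Lemma \ref{Lem:Sum}, it is a vector space containing the real elements of $E$. By Lemma \ref{Lem:Conj}(2) it is stable under cubes, hence under triple products by polarisation. Its complexification therefore contains $e_n$ whenever $n$ is the sum of an odd number of elements of $K_0$, and every $n\in\Z^3$ is of this form.
\end{proof}

\section{Non-degeneracy of the Malliavin derivative}\label{Sec:Malliavin}

\subsection{A sublevel estimate}

Let $\square=\{x\in\mathbb C:|\operatorname{Re}x|,|\operatorname{Im}x|\le1/2\}$, which has unit area. The proof of the next lemma combines Weierstrass division with an auxiliary polynomial found by counting dimensions, as in Siegel's lemma.

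\begin{lemma}\label{Lem:Sublevel}
There is a universal $c>0$ with the following property. Let $m,M\ge1$ and $0<\rho\le c/M$. Let $f(z,z')$ be holomorphic on $\D^M\times\D^M$, with $|f(z,z')-\sum_iz_i^m|\le1/(8\sqrt M)$. Then the set
\[
\Sigma=\big\{x\in\square^M:\ \max_i|\partial_{z_i}f(\rho^2x,\rho\bar x)|\le\rho^{800m}\big\}
\]
has measure at most $2^{-M}$.
\end{lemma}

\begin{proof}
Put $d=100m$, $L=8d$, $\varrho=1-\frac1{2m}$ and $F_i(z,z')=m^{-1}\varrho^{1-m}(\partial_{z_i}f)(\varrho z,z')$. By Cauchy's estimate, $|F_i-z_i^{m-1}|\le1/(2\sqrt M)$ on $\D^{2M}$. For $x\in\Sigma$ we have $|F_i|\le(2\rho)^L$ at the point $\pi(x)=(\rho^2x/\varrho,\rho\bar x)$.

\textit{Division.} Let $H$ be the Hardy space of $\D^{2M}$, in which the monomials are orthonormal. Let $H_0$ be the closed span of the monomials of degree less than $m-1$ in each $z_i$. Sort the other monomials according to the first $i$ for which this fails. This splits any $P\in H$ as $P_0+\sum_{i\ge1}z_i^{m-1}P_i$, with $P_0\in H_0$ and $\sum_{i\ge0}\|P_i\|^2=\|P\|^2$.

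The operator $P\mapsto P_0+\sum F_iP_i$ is within $1/2$ of the identity, hence invertible. So there are linear maps $T_i$ of norm at most $2$, with $T_0$ taking values in $H_0$, such that $P=T_0P+\sum F_iT_iP$. Iterating $M$ times,
\begin{equation}\label{Eq:Division}
P=\sum_{|\gamma|<M}F^\gamma R_\gamma P+\sum_{i_1,\dots,i_M}F_{i_1}\cdots F_{i_M}\,T_{i_M}\cdots T_{i_1}P,
\end{equation}
where the $R_\gamma:H\to H_0$ are linear and $\sum_\gamma\|R_\gamma\|\le2(2M)^M$.

\textit{An auxiliary polynomial.} We ask that no $R_\gamma P$ contain a monomial of total degree less than $LM$ in $z'$. The number of linear conditions is at most
\[
4^Mm^M\binom{LM+M}M\le\big(4em(L+1)\big)^M<d^{2M}.
\]
Hence there is a solution $P$ with $\|P\|=1$ which is a polynomial of degree less than $d$ in each variable.

Evaluation at $\pi(x)$ has norm at most $(4/3)^M$ on $H$. On functions without monomials of degree less than $LM$ in $z'$, it has norm at most $(4/3)^M(2\rho)^{LM}$. So \eqref{Eq:Division} gives
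\begin{equation}\label{Eq:Psmall}
|P(\pi(x))|\le(8M)^M(2\rho)^{LM},\qquad x\in\Sigma .
\end{equation}

\textit{A negative moment.} Let $p(a)=p_*\prod_j(a-\zeta_j)$ be a polynomial in one variable, of degree at most $2d$. The largest modulus $[p]$ of its coefficients is at most $|p_*|\prod(1+|\zeta_j|)$. Since $\int_{-1/2}^{1/2}|a-\zeta|^{-1/2}da\lesssim(1+|\zeta|)^{-1/2}$, H\"older's inequality yields
\[
\int_{-1/2}^{1/2}|p(a)|^{-\frac1{4d}}da\le C[p]^{-\frac1{4d}},
\]
with $C$ universal. Integrating one variable at a time, the same holds with constant $C^{2M}$ for polynomials of degree at most $2d$ in each of $2M$ real variables.

Apply this to $p=P\circ\pi$, a polynomial in $(\operatorname{Re}x,\operatorname{Im}x)$. The sum of the moduli of its coefficients is at least the corresponding sum in the variables $(x,\bar x)$, which is at least $\rho^{3dM}$. Hence $[p]\ge(2d)^{-2M}\rho^{3dM}$. By \eqref{Eq:Psmall} and Markov's inequality,
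\[
|\Sigma|\le C^M\rho^{-3M/4}(8M)^{M/4}(2\rho)^{2M},
\]
which is at most $2^{-M}$ if $c$ is small.
\end{proof}

\subsection{The dual equation}

Let $\tau=N^{-15/8}$ and $s_i=s_0+i\tau$ for $0\le i\le4$. The linear forms below are the values at time $s_3$ of solutions of the dual linearised equation. We cover them by a squeezing argument, as in \cite{Lad}.

\begin{lemma}\label{Lem:Net}
For large $N$ and $\xi\in\Omega_1$, the set
\[
\big\{\lambda\circ D_yS_{s_3,s_4}\big(S_{s_2,s_3}(y,0),0\big):\ \lambda\in X^*,\ \|\lambda\|\le1,\ \|y\|_\beta\le1\big\}
\]
is covered by $\exp(N^{14})$ balls of $X^*$ of radius $O(2^{-N^2})$.
\end{lemma}

\begin{proof}
Cut each of $[s_2,s_3]$ and $[s_3,s_4]$ into $N^2$ equal steps. All the orbits stay in a fixed ball of $X$. By \eqref{Eq:Smoothing}, the flow $S$ over one step satisfies $\|(1-\Pi)D_yS\|\le1/4$ on this ball, where $\Pi=\Pi_{N^3}$ has rank $O(N^9)$.

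Consider a subset of diameter $\varrho$. Its image under $\Pi S$ has diameter $O(\varrho)$, so it can be cut into $\exp(CN^9)$ pieces of diameter $\varrho/4$. Its image under $S$ is therefore a union of $\exp(CN^9)$ sets of diameter $\varrho/2$. After $N^2$ steps, the points $S_{s_2,s_3}(y,0)$ are covered by $\exp(CN^{11})$ sets of diameter $O(2^{-N^2})$.

Since $D_yS_{s_3,s_4}$ is Lipschitz, it suffices to consider it at one point of each set. There it is a product of $N^2$ operators, each of which is the sum of an operator of rank $O(N^9)$ and an operator of norm at most $1/4$. So it is within $2^{-N^2}$ of an operator of rank $O(N^{11})$ and of bounded norm. The image of the unit ball under the adjoint of the latter is covered by $\exp(CN^{13})$ balls of radius $2^{-N^2}$.
\end{proof}

\subsection{The lower bound}

Write $J^\xi=J^\xi_{s_0,s_4}$ and $A^\xi h=\int_{s_0}^{s_4}J^\xi_{t,s_4}h(t)\,dt$. For $h$ supported in $(s_0,s_4)$, the latter is the Malliavin derivative of $u(s_4)$ in the direction $h$. Set $\Lambda=\exp(2N^{1.7})$.

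\begin{proposition}\label{Prop:Malliavin}
For large $N$, there are a space $G$ of real controls supported in $(s_0,s_4)$, with $\dim G\lesssim N^{18}$, and an event $B$ with $\P(B)\le e^{-N}$, such that the following holds. For every $\xi\in\Omega_1\setminus B$ and every real $y\in X$, there is $h\in G$ with
\[
\|h\|_\cH\le\Lambda\|y\|_\beta,\qquad\|J^\xi y+A^\xi h\|_\beta\le\tfrac14\|y\|_\beta .
\]
\end{proposition}

\begin{proof}
Let $M=N^{15}$, $\ell=N^{0.6}$, $\rho=e^{-2\ell}$ and $\epsilon=\exp(-N^{1.7})$. For each $|n|\le N$, take the control of Proposition \ref{Prop:Monomial} with $a=M^{-4}$. Let $g_{n,1},\dots,g_{n,M}$ be its consecutive translates starting at time $s_1$, as in Lemma \ref{Lem:Sum}(2). They are supported in $(s_1,s_2)$, and the norms on the left of \eqref{Eq:Size} are at most $e^\ell$. Let $G$ be the span of their real and imaginary parts.

Let $B_n$ be the set of $\xi\in\Omega_1$ for which some $\lambda$ in the unit ball of $X^*$ satisfies
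\begin{equation}\label{Eq:Bn}
|\lambda(J^\xi_{s_1,s_4}e_n)|>N^{-4},\qquad\max_i|\lambda(A^\xi g_{n,i})|<\epsilon .
\end{equation}
It is measurable because this ball is weak-$*$ separable. Let $B=\bigcup_nB_n$.

\textit{Step 1: the conclusion holds outside $B$.} Let $\|y\|_\beta=1$. Let $\lambda$ be a real linear form of norm at most $1$, extended complex-linearly, with $|\lambda(J^\xi y)|>1/4$. By \eqref{Eq:Smoothing}, $(1-\Pi_N)J_{s_0,s_1}y$ is $o(1)$ in $X$. Since $\Pi_NJ_{s_0,s_1}y$ has $O(N^3)$ bounded Fourier coefficients, the first inequality in \eqref{Eq:Bn} holds for some $n$.

If $\xi\notin B$, the second inequality must fail. The norm of $\lambda\circ A^\xi$ on $(G,\|\cdot\|_\cH)$ is then at least $\epsilon e^{-\ell}/2$, which exceeds $\|J^\xi\|/\Lambda$. So every real $\lambda$ of norm at most $1$ satisfies
\[
|\lambda(J^\xi y)|-\Lambda\|\lambda\circ A^\xi\|_{G^*}\le1/4 .
\]
The Hahn--Banach theorem provides the required $h$.

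\textit{Step 2: averaging over small shifts.} Fix $n$ and drop it from the notation $g_{n,i}$. For $x\in\square^M$, consider the real shift $h_x=\rho^2\sum_i(x_ig_i+\bar x_i\bar g_i)$. It satisfies $\|h_x\|_\cH\le\rho$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, $\P(B_n)^2\le e\,\P(\xi+h_x\in B_n)$. Integrating in $x$,
\begin{equation}\label{Eq:Average}
\P(B_n)^2\le e\,\E|\Sigma_\xi|,\qquad\Sigma_\xi=\{x\in\square^M:\xi+h_x\in B_n\}.
\end{equation}

Fix $\xi$ with $\Sigma_\xi\ne\emptyset$ and choose $x_0\in\Sigma_\xi$. From now on $S$ and $J$ refer to the noise $\xi+h_{x_0}\in\Omega_1$. Let $\mathcal M$ be the set of centres given by Lemma \ref{Lem:Net} for this noise; their norms are bounded. For $\mu\in\mathcal M$, set $c_\mu=\mu(J_{s_1,s_3}e_n)$ and
\[
f_\mu(z,z')=\mu\Big(S_{s_1,s_3}\Big(0,\ w+\sum_iz_ig_i\Big)\Big),\qquad w=-h_{x_0}+\rho\sum_iz_i'\bar g_i .
\]

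On $\D^{2M}$ we have $|w|\lesssim Me^{-\ell}$. By Lemma \ref{Lem:Sum}(2), the control $\sum z_ig_i$ produces $M^{-4}\sum z_i^me_n$ at level $Q_N$. Afterwards the flow satisfies $S(y,w)=Jy+O(\|y\|_\beta^2+|w|)$. Using also \eqref{Eq:J2}, we see that $f_\mu$ is defined and holomorphic on $\D^{2M}$, with
\begin{equation}\label{Eq:Fermat}
f_\mu(z,z')=c_\mu M^{-4}\sum_iz_i^m+O(N^2M^{-6}).
\end{equation}

\textit{Step 3: the measure of $\Sigma_\xi$.} Let $x\in\Sigma_\xi$, and let $\lambda$ satisfy \eqref{Eq:Bn} for the noise $\xi+h_x$. By Lemma \ref{Lem:Consistency}, the linearisation for this noise is the derivative of $S$ along the solution with forcing $h_x-h_{x_0}$. This forcing is the one corresponding to $(z,z')=(\rho^2x,\rho\bar x)$. It is $O(\rho)$ and vanishes after time $s_2$.

Hence $\lambda\circ J^{\xi+h_x}_{s_3,s_4}$ belongs to the set of Lemma \ref{Lem:Net}, and it is within $\epsilon^2$ of some $\mu\in\mathcal M$. For this $\mu$,
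\[
c_\mu=\lambda(J^{\xi+h_x}_{s_1,s_4}e_n)+O(N\rho),\qquad\partial_{z_i}f_\mu(\rho^2x,\rho\bar x)=\lambda(A^{\xi+h_x}g_i)+O(\epsilon^2e^\ell).
\]
So $|c_\mu|\ge N^{-4}/2$, and all these derivatives are at most $2\epsilon$ in modulus.

By \eqref{Eq:Fermat}, the function $f=M^4f_\mu/c_\mu$ is within $O(N^6M^{-2})$ of $\sum z_i^m$, so Lemma \ref{Lem:Sublevel} applies to it. Since $\rho^{800m}\ge\exp(-CN^{1.6})$ is much larger than $N^4M^4\epsilon$, the point $x$ belongs to the corresponding set $\Sigma$. Summing over $\mu$ gives $|\Sigma_\xi|\le\exp(N^{14})\,2^{-N^{15}}$. We conclude by \eqref{Eq:Average} and a sum over $n$.
\end{proof}

\section{Existence of densities}\label{Sec:Densities}

\subsection{An exact coupling}

\begin{proposition}\label{Prop:Coupling}
For every $\eta>0$ there are $t_*\in(T/2,T)$ and $\varrho>0$ with the following property. For every real $X$-valued Borel function $y$ of $\xi_{<t_*}$, there is a Borel map $\xi\mapsto h(\xi)$ into the real elements of $L^2((t_*,T),E)$ such that
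\begin{enumerate}
\item the law of $\xi+h(\xi)$ is within $\eta$ of $\P$ in total variation;
\item outside an event of probability $\eta$, the bound $\|y\|_\beta\le\varrho$ implies $S^\xi_{t_*,T}(y,h(\xi))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\P(\Omega_1)\ge1-\eta/2$. Let
\[
N_j=\lfloor j^{4/7}\rfloor,\qquad t_j=T-4\sum_{i\ge j}N_i^{-15/8};
\]
the series converges since $\frac47\cdot\frac{15}8>1$. We will take $t_*=t_{j_0}$ and $\varrho=2^{-j_0}$ with $j_0$ large. For $j\ge j_0$, let $G_j,B_j,\Lambda_j$ be given by Proposition \ref{Prop:Malliavin} with $N=N_j$ and $[s_0,s_4]=[t_j,t_{j+1}]$. Since $j\ge N_j^{7/4}$,
\begin{equation}\label{Eq:Budget}
2^{-j}\Lambda_j^3(\dim G_j)^2\le e^{-N_j}.
\end{equation}
Call $\xi$ \emph{good} if $\xi\in\Omega_1$ and, for all $j\ge j_0$, we have $\xi\notin B_j$ and $\xi+x\in\Omega_0$ for almost every $x\in G_j$. This has probability at least $1-\eta$ for large $j_0$.

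\textit{Step 1: a Lipschitz choice of control.} Fix $j$, and a dense sequence in the ball of radius $\Lambda_j$ of $(G_j,\|\cdot\|_\cH)$. For a real unit vector $e\in X$, let $k(\xi,e)$ be the first term $k$ of this sequence with $\|J^\xi e+A^\xi k\|_\beta<0.3$, and $0$ if there is none. Let $k_j(\xi,e)$ be the average of $k(\xi+x,e)$ over the ball $\|x\|_\cH\le\Lambda_j^{-2}$ of $G_j$.

The function $k_j$ depends on $\xi$ only through $\xi_{<t_{j+1}}$ and is bounded by $\Lambda_j$. Along $G_j$ it is Lipschitz with constant $\Lambda_j^3\dim G_j$, being the average of a bounded function over a ball.

Let $\xi$ be good. By Lemma \ref{Lem:Consistency}, for almost every $x$ in the averaging ball, $J^{\xi+x}$ and $A^{\xi+x}$ are within $O(\Lambda_j^{-2})$ of $J^\xi$ and $A^\xi$. So the search defining $k(\xi+x,e)$ succeeds, and $\|J^\xi e+A^\xi k(\xi+x,e)\|_\beta\le1/3$. By convexity,
\begin{equation}\label{Eq:Third}
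\|J^\xi e+A^\xi k_j(\xi,e)\|_\beta\le1/3 .
\end{equation}

\textit{Step 2: the iteration.} Starting from $y_{j_0}=y$, define
\[
h_j=\|y_j\|_\beta\,k_j\big(\xi,y_j/\|y_j\|_\beta\big),\qquad y_{j+1}=S^\xi_{t_j,t_{j+1}}(y_j,h_j).
\]
We set $h_j=0$ unless $0<\|y_j\|_\beta\le2^{-j}$, and $y_{j+1}=0$ if the solution does not exist. Then $y_j$ is a function of $\xi_{<t_j}$ and $h_j$ is a function of $\xi_{<t_{j+1}}$. By \eqref{Eq:Budget}, the series $h=\sum h_j$ converges in $\cH$ for every $\xi$.

If $\xi$ is good and $\|y_j\|_\beta\le2^{-j}$, then \eqref{Eq:Third} and Taylor's formula give
\[
\|y_{j+1}\|_\beta\le\tfrac13\|y_j\|_\beta+C\Lambda_j^2\|y_j\|_\beta^2\le2^{-j-1}.
\]
So if $\xi$ is good and $\|y\|_\beta\le\varrho$, then $S^\xi_{t_*,t_j}(y,h)=y_j\to0$. By Lemma \ref{Lem:Local} the solution extends continuously to time $T$, where it vanishes. This proves (2).

\textit{Step 3: the law of the shifted noise.} Let $\Theta_j(\xi)=\xi+h_j(\xi)$. Write $\xi=\xi^\perp+x$, where $x$ is a standard Gaussian vector of $(G_j,\|\cdot\|_\cH)$ independent of $\xi^\perp$. The elements of $G_j$ vanish before $t_j$, so $y_j$ depends only on $\xi^\perp$.

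Given $\xi^\perp$, the map $\Theta_j$ therefore acts as $x\mapsto x+b(x)$, where $b$ is bounded and Lipschitz with constants at most $e^{-N_j}/\dim G_j$. This is a bi-Lipschitz bijection. By the change of variables formula, it changes the law of $x$ in total variation by at most
\[
\E\Big|\det(1+Db(x))\,e^{-\langle x,b(x)\rangle-|b(x)|^2/2}-1\Big|\lesssim e^{-N_j}.
\]

Shifts supported after $t_{i+1}$ do not affect $h_i$. Hence
\[
\Theta_{j_0}\circ\dots\circ\Theta_j(\xi)=\xi+\sum_{i=j_0}^jh_i(\xi).
\]
By the triangle inequality, the law of this variable is within $C\sum_{i\ge j_0}e^{-N_i}$ of $\P$. Total variation is lower semicontinuous under weak convergence, so (1) follows by letting $j\to\infty$.
\end{proof}

\begin{proposition}\label{Prop:Equiv}
Let $u$ and $u'$ be the solutions started from $u_0$ and $u_0'$, two Borel functions of $\xi_{<0}$. Then the laws of their restrictions to $[T,\infty)$ are equivalent. For deterministic initial data, these laws depend continuously on the initial condition in total variation.
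\end{proposition}

\begin{proof}
Fix $\eta>0$, and take $t_*$ and $\varrho$ from Proposition \ref{Prop:Coupling}; they do not depend on $u_0'$. Let $g(\xi)$ be a Borel function of $\xi_{<t_*}$ taking countably many values, all of them real controls supported in $(0,t_*)$. By the Cameron--Martin theorem, the law of $\Psi(\xi)=\xi+g(\xi)$ is absolutely continuous with respect to $\P$.

Apply Proposition \ref{Prop:Coupling} to $y=u'(t_*;\Psi(\xi))-u(t_*;\xi)$, which lies in $X$ almost surely by Lemma \ref{Lem:Consistency}. Let $\Theta(\xi)=\xi+h(\xi)$, so that $\Psi\circ\Theta(\xi)=\xi+g(\xi)+h(\xi)$. If this noise belongs to $\Omega_0$ and $S^\xi_{t_*,T}(y,h)=0$, then Lemma \ref{Lem:Consistency} gives
\[
u'(t;\Psi\circ\Theta(\xi))=u(t;\xi),\qquad t\ge T .
\]
The set $\Psi^{-1}(\Omega_0^c)$ is null. Hence, for every Borel set $A$ of paths on $[T,\infty)$,
\begin{equation}\label{Eq:Compare}
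\P(u\in A)\le\P\big(u'(\cdot\,;\Psi(\xi))\in A\big)+2\eta+\P(\|y\|_\beta>\varrho).
\end{equation}

For continuity, take $g=0$. As $u_0'\to u_0$, we have $\|y\|_\beta\to0$ almost surely, by the continuity of the flow and Lemma \ref{Lem:Local}. Taking the supremum over $A$ in \eqref{Eq:Compare} proves the claim.

For equivalence, let $r=u'-u$, both solutions being driven by $\xi\in\Omega_1$. Choose a real trigonometric polynomial $f$ with rational coefficients such that $\|r(t_*)+f\|_\beta<\varrho/2$. By Proposition \ref{Prop:Real} and \eqref{Eq:Free}, a real control which produces $f$ at a high enough level, placed just before $t_*$, achieves $\|y\|_\beta\le\varrho$. Only countably many controls are involved as $f$ and the level vary. Let $g(\xi)$ be the first of them for which $\|y\|_\beta\le\varrho$, and $0$ if there is none.

The last term of \eqref{Eq:Compare} is then at most $\eta$. If $\P(u'\in A)=0$, the first term on its right-hand side vanishes, so $\P(u\in A)\le3\eta$. Since $\eta$ is arbitrary and the roles of $u$ and $u'$ can be exchanged, the laws are equivalent.
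\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{Th:Main}]
We use a standard construction for order-preserving systems, see \cite{CS}. By Proposition \ref{Prop:Sol}(3), for fixed $t$ all the $\Phi_{s,t}(v)$ with $s\le t-1$ lie in one compact subset of $\cC^{-\beta}$. The comparison principle for \eqref{Eq:Reg} passes to the limit. So the limits $u_s^\pm(t)=\lim_{c\to\pm\infty}\Phi_{s,t}(c)$, taken over constant initial data, exist and
\begin{equation}\label{Eq:Sandwich}
u_s^-(t)\le\Phi_{s,t}(v)\le u_s^+(t)
\end{equation}
as distributions. This holds first for smooth $v$, and then for all $v$ by density.

By \eqref{Eq:Sandwich} and the flow property, $u_s^\pm(t)$ is monotone in $s$. The limits $u^-\le u^+$ as $s\to-\infty$ are solutions on $\R$. They are covariant under time translations, and $u^\pm(0)$ are Borel functions of $\xi_{<0}$.

The noise is ergodic since it has a spectral density. So the time averages of $\arctan\langle u^\pm(t),1\rangle$ converge almost surely to their expectations. By Proposition \ref{Prop:Equiv}, these two constants are equal. It follows that the nonnegative distribution $u^+(t)-u^-(t)$ has zero mass almost surely, so $u^+=u^-=:u^*$. Statement (1) follows from \eqref{Eq:Sandwich} and compactness. Statement (2) is Proposition \ref{Prop:Equiv} with $u_0'=u^*(0)$.
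\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Markov}]
If $K+K$ generates $\Z^3$, then Assumption \ref{asn:Gen} holds for some finite $K_0\subset K$. By Theorem \ref{Th:Main}, the $P_t(v,\cdot)$ are continuous in $v$ in total variation, and equivalent to the law $\mu$ of $u^*(0)$, which is invariant.

By Proposition \ref{Prop:Sol}(3), there is a compact set $\cK$ with $\inf_vP_1(v,\cK)\ge1/2$. The continuous function $\|P_1(v,\cdot)-P_1(v',\cdot)\|_\TV$ is strictly less than $1$, hence at most $1-c$ on $\cK^2$. Therefore $\|P_2(v,\cdot)-P_2(v',\cdot)\|_\TV\le1-c/4$ for all $v,v'$. This gives uniqueness and exponential convergence.

Conversely, suppose that $K+K$ does not generate $\Z^3$. The set $O$ of sums of an odd number of elements of $K$ is then empty or a coset of a proper subgroup, and $O+O+O\subset O$. Pick $n\notin O$. The solution of \eqref{Eq:Reg} started from $0$ has spectrum in $O$, so the $n$-th Fourier coefficient of $\Phi_{0,t}(0)$ vanishes almost surely.

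Let $v_a=a\cos(2\pi n\cdot x)$ with $0<a\le1$. Apply Lemmas \ref{Lem:Consistency} and \ref{Lem:Local}(1) around a solution started at time $-1$. With Cauchy's estimate and \eqref{Eq:J2}, they give
\[
\|\Phi_{0,t}(v_a)-\Phi_{0,t}(0)-v_a\|_{-\beta}\le C(\xi)\,t^{0.1}a\qquad\text{for }t\le1/C(\xi).
\]
So for a small deterministic $t$ and every $a$, the $n$-th Fourier coefficient of $\Phi_{0,t}(v_a)$ is nonzero with probability at least $1/2$. Thus $P_t$ is not strong Feller.
\end{proof}

\section{Some technical proofs}\label{Sec:Tech}

\subsection{The stochastic objects}

Let $\cI=(\partial_t-\Delta+1)^{-1}$ on $\R\times\T^3$, and let $\circ$ be the resonant product in space. Dropping $\eps$ from the notation, set
\[
Z=\cI\xi_\eps,\quad\mathsf a=\E Z^2,\quad Z_2=Z^2-\mathsf a,\quad Z_3=Z^3-3\mathsf aZ,\quad\mathsf b=\E[\cI Z_2\circ Z_2].
\]
For white noise the next lemma is contained in \cite{CC,MWX,JP}. We check that the boundedness of $\sigma$ is enough.

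\begin{lemma}\label{Lem:Trees}
Almost surely, for every $\kappa>0$, the processes
\[
Z,\quad Z_2,\quad\cI Z_2,\quad\cI Z_3,\quad\cI Z_3\circ Z,\quad\cI Z_2\circ Z_2-\mathsf b,\quad\nabla\cI Z_2\circ\nabla\cI Z_2-\mathsf b,\quad\cI Z_3\circ Z_2-3\mathsf bZ
\]
converge locally uniformly in time in $\cC^{\gamma-\kappa}$, with $\gamma=-\frac12,-1,1,\frac12,0,0,0,-\frac12$ respectively. For $\theta\le1/8$, the processes $Z$ and $\cI Z_3$ also converge in $C^\theta_{\rm loc}(\R,\cC^{\gamma-2\theta-\kappa})$.
\end{lemma}

\begin{proof}
We first show that, at a fixed time, the $n$-th Fourier coefficient of each process has second moment $O(\jb n^{-3-2\gamma+\kappa})$, uniformly in $\eps$.

For $p=(\omega,k)$, let $\jb p=(1+|\omega|+|k|^2)^{1/2}$. The symbol of $\cI$ is $O(\jb p^{-2})$, and
\[
\int\jb q^{-a}\jb{p-q}^{-b}dq\lesssim\jb p^{5-a-b},\qquad a,b<5<a+b,
\]
the integral being over $\R\times\Z^3$. So $Z,Z_2,Z_3$ have spectral densities bounded by multiples of $\jb p^{-4},\jb p^{-3},\jb p^{-2}$. Integrating in $\omega$ gives the bounds $\jb n^{-2},\jb n^{-1},\jb n^{-5},\jb n^{-4}$ for the first four processes.

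We expand the resonant products in Wiener chaos and bound each component by the norm of its unsymmetrised kernel. Let $p=(\omega,k)$ and $p'=(\omega',n-k)$ be the total frequencies of the uncontracted noises in the two factors.

\textit{No contraction.} Resonance forces $\jb k\asymp\jb{n-k}\gtrsim\jb n$. For the first three products we get $\sum\jb k^{-6}\lesssim\jb n^{-3}$, and for the last one $\sum\jb k^{-5}\lesssim\jb n^{-2}$.

\textit{One contraction.} The contraction yields a multiplier bounded by
\[
\int\jb q^{-4}\jb{p+q}^{-2}\tun_{\jb{p+q}\gtrsim\jb n}\,dq\lesssim(\jb k+\jb n)^{-1}.
\]
For the product of gradients, $\jb{p+q}^{-2}$ is replaced by $\jb{p+q}^{-1}\jb{p'-q}^{-1}$, and the same bound follows by Cauchy--Schwarz. The second moment is thus $O(\jb n^{-3})$ for $\cI Z_3\circ Z$. For the other products it is bounded by
\[
\sum_k\jb k^{-j}\jb{n-k}^{-2}(\jb k+\jb n)^{-2}\lesssim\jb n^{-1-j},
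\]
with $j=2$ for the second and third products and $j=1$ for the last.

\textit{Two contractions.} For $\cI Z_2\circ Z_2$ we get $\mathsf b$. For the gradients we get $\mathsf b-\E(\cI Z_2)^2$ by stationarity, and the last term converges. For $\cI Z_3\circ Z_2$ we get the multiplier $3\mathsf m(p)$ applied to $Z$, where
\[
\mathsf m(p)=\int\sigma_2(q)\,\Xi(k+l,l)\,\hat\cI(p+q)\,dq,\qquad\mathsf m(0)=\mathsf b .
\]
Here $\sigma_2$ is the spectral density of $Z_2$, $l$ is the spatial part of $q$, and $\Xi$ is the resonance cutoff. The region $\jb q\lesssim\jb p$ contributes $O(\log(2\jb p))$ to $\mathsf m(p)-\mathsf m(0)$. Outside it, $|\hat\cI(p+q)-\hat\cI(q)|\lesssim\jb p\jb q^{-3}$, and $\Xi=1$ unless $|l|\lesssim\jb k$. So the rest contributes $O(1)$, and the second moment is $O(\jb n^{-2+\kappa})$.

All these estimates survive the insertion of a small power of any of the frequencies, at the cost of a small power of $\jb n$. This gives a small power of $|t-s|$ for time increments, and of $\eps$ for differences of regularisations. For $Z$ and $\cI Z_3$ one may insert $|\omega(t-s)|^{2\theta}$ with any $\theta<1/2$. We conclude by the equivalence of moments and Kolmogorov's criterion, as in \cite[Section 3]{MWX}, and by the Borel--Cantelli lemma.
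\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Sol}]
Let $\Omega_0$ be the event of Lemma \ref{Lem:Trees}, and let $C_\eps$ be $3\mathsf a-9\mathsf b$ plus a fixed constant. We use the following deterministic result, see \cite[Theorem 1.1 and Sections 1.2, 2]{MW}. Suppose that the processes of Lemma \ref{Lem:Trees} are given on $[0,1]$ with the stated regularities. Then for every initial condition in $\cC^{-3/5}$ there is a solution $u=Z-\cI Z_3+\tilde u$ on $[0,1]$ with
\[
\tilde u\in C([0,1],\cC^{-3/5})\cap C((0,1],\cC^{1/2+2\kappa})\cap C^{1/8}_{\rm loc}((0,1],L^\infty).
\]
It depends continuously on these processes and on the initial condition, and it solves \eqref{Eq:Reg} when they are the regularised ones. Moreover $\|\tilde u(1)\|_{-1/2}$ is bounded independently of the initial condition. Applying this on successive unit intervals gives all the assertions.
\end{proof}

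\subsection{The linearised flow}

\begin{proof}[Proof of Proposition \ref{Prop:J}]
Following \cite{JP}, let $Y=3\cI Z_2$. A function $r$ solves the linearisation of \eqref{Eq:Reg} if and only if $\tilde r=e^Yr$ solves
\begin{equation}\label{Eq:Transformed}
(\partial_t-\Delta)\tilde r=-2\nabla Y\cdot\nabla\tilde r+V\tilde r,
\end{equation}
where, up to a fixed constant,
\[
V=-Y+\big(|\nabla Y|^2-9\mathsf b\big)-6Z(u_\eps-Z)-3(u_\eps-Z)^2 .
\]
By Lemma \ref{Lem:Trees} and the previous proof, $Y$ converges in $\cC^{1-\kappa}$ and $V$ converges in $\cC^{-1/2-\kappa}$, locally uniformly on $(0,\infty)$. Choose $\kappa<1/10$ with $|a|,|b|<1-2\kappa$.

The right-hand side of \eqref{Eq:Transformed} is bounded in $\cC^{-1/2-\kappa}$ by $C\|\tilde r\|_{1+2\kappa}$. Let $\tilde r(s)=f\in\cC^\gamma$ with $|\gamma|<1-2\kappa$. The heat semigroup estimates and a contraction argument give
\[
\|\tilde r(t)\|_{1+2\kappa}\lesssim(t-s)^{-\frac{1+2\kappa-\gamma}2}\|f\|_\gamma,
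\]
with continuous dependence on $(Y,V)$. This singularity is integrable. Inserting the bound into Duhamel's formula, we find for every $|\gamma'|<1-2\kappa$
\[
\|\tilde r(t)-e^{(t-s)\Delta}f\|_{\gamma'}\lesssim(t-s)^{\frac{1+\gamma-2\kappa}2-\frac{(\gamma'+1/2+\kappa)_+}2}\|f\|_\gamma\lesssim(t-s)^{\frac{\gamma-\gamma'}2}\|f\|_\gamma .
\]
So the propagator $\tilde J$ of \eqref{Eq:Transformed} satisfies \eqref{Eq:J1} and \eqref{Eq:J2}, and it converges as $\eps\to0$. Multiplication by $e^{\pm Y(t)}$ is bounded on $\cC^a$ and on $\cC^b$. Hence $J_{s,t}=e^{-Y(t)}\tilde J_{s,t}e^{Y(s)}$ converges and satisfies \eqref{Eq:J1}.

For \eqref{Eq:J2}, it remains to bound $Df$, where $D=e^{Y(s)-Y(t)}-1$. By its equation, $Y$ is Lipschitz in time with values in $\cC^{-1-\kappa}$. By interpolation,
\[
\|Y(t)-Y(s)\|_\gamma\lesssim(t-s)^{\frac{1-\kappa-\gamma}2},\qquad|\gamma|<1-\kappa,
\]
and the case $\gamma=0$ holds in $L^\infty$. The same bound holds for $D$. For $\gamma>0$ this follows by composition. For $\gamma\le0$ it follows because $D-(Y(s)-Y(t))$ is $O((t-s)^{1-\kappa})$ in $L^\infty$. Taking $\gamma=\max(a,\kappa-b)$, we obtain
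\[
\|Df\|_a\lesssim\|D\|_\gamma\|f\|_b\lesssim(t-s)^{\frac{b-a}2}\|f\|_b.\qedhere
\]
\end{proof}

\end{document}
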